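# Chemical distance in level sets of the planar Gaussian free field is linear

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ding and Wirth proved that the chemical distance across an annulus of size $N$, in a level set of the two-dimensional metric-graph Gaussian free field, is $O(N(\log N)^{1/4})$. They asked whether it is in fact linear. We prove that it is. We also prove a linear point-to-point bound for sign clusters, or equivalently for clusters of the critical loop soup on the metric graph.

## 1. Introduction

Let $|\cdot|$ be the sup norm, $B(z,s)=\{x\in\mathbb Z^2:|x-z|\le s\}$ and $V_N=B(0,N)$. For a box $U$, let $\partial U$ be its outermost layer and $U^\circ=U\setminus\partial U$. Put
$$\mathcal E(f,g)=\sum_{\text{edges }xy}(f_x-f_y)(g_x-g_y).$$
The discrete Gaussian free field (GFF) $\phi$ on $V_N$ vanishes on $\partial V_N$ and has density proportional to $e^{-\mathcal E(\phi,\phi)/2}$. The *metric-graph GFF* extends $\phi$ along the unit edges by independent standard Brownian bridges. The *chemical distance* $D_h(A,B)$ is the least length of a path from $A$ to $B$ in the metric-graph level set $\{\phi\ge h\}$. It is infinite if there is no such path.

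**Previous results.** Fix $h\in\mathbb R$ and $0<\alpha<\beta<\gamma<1$.

- Ding and Li [6] found level-set crossings of length at most $Ne^{(\log N)^\chi}$, for any $\chi>1/2$.
- Ding and Wirth [7, Theorem 1 and Remark 2] showed that $\{D_h(V_{\alpha N},\partial V_{\gamma N})<\infty\}$ has probability bounded below. Conditionally on this event, they proved that $D_h(V_{\alpha N},\partial V_{\beta N})/(N(\log N)^{1/4})$ is tight. The first open question listed in [7] is "whether the chemical distance is linear or not".
- In 2026, Bi, Gao and Li [2] extended the bound $N(\log N)^{1/4}$ to vertex level sets, conditionally on connectivity.
- For two-sided level sets $\{|\phi|\le a\}$, by contrast, macroscopic paths have length at least $N^{1+\varepsilon}$ (Gao and Zhang [8]).

We answer the question of Ding and Wirth.

**Theorem 1.** There is $C=C(h,\alpha,\beta,\gamma)$ such that, for all large $N$ and all $\lambda\ge1$,
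$$\mathbb P\big(D_h(V_{\alpha N},\partial V_{\beta N})>\lambda N,\ D_h(V_{\alpha N},\partial V_{\gamma N})<\infty\big)\le C\lambda^{-1/3}.$$

The distance is always at least $(\beta-\alpha)N-1$, so the order $N$ is sharp.

**Theorem 2.** There is an absolute constant $C$ such that, for all distinct $x,y\in V_{N/2}$ and all $\lambda\ge1$,
$$\mathbb P\big(D_0(x,y)>\lambda N\ \big|\ D_0(x,y)<\infty\big)\le C\lambda^{-1/3}.$$

By Lupu's coupling [11], Theorem 2 also applies to clusters of the critical metric-graph loop soup. Theorem 1 implies that, with probability bounded below, the vertex level set of the discrete GFF contains an annulus crossing with $O(N)$ steps. We do not prove the version conditioned only on vertex connectivity.

**Method.** Ang [1] used short paths in level sets to bound distances in Liouville first passage percolation (LFPP). He compared the fields involved by Dirichlet-orthogonal projection onto piecewise affine functions. Our argument is loosely analogous, but goes from LFPP to level sets.

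The mechanism that shortens LFPP distances at small parameter is due to Ding and Goswami [4]; see also Leighton and Shor [10]. Bending a segment by an angle $\theta$ lengthens it by a factor $1+O(\theta^2)$, but can shift the field along it by order $\sqrt\theta$. We bend by $\theta_j\asymp j^{-2/3}$ at the $j$-th scale, and decide each bend from a Dirichlet projection onto a piecewise affine function. The length stays bounded, while the gain $j^{2/3}$ beats the fluctuations $j^{1/2}$.

The resulting curve still has gaps where the field is low. To cross them, we measure the progress of the exploration of [7] by an electric current. A deterministic inequality compares currents across scales with no logarithmic loss. This gives $L\le CL^{16/17}$ for the best constant $L$ in a linear bound. We use ideas from [4, 10], but none of their theorems.

## 2. The exploration and the main estimate

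Constants $c,C$ may change from line to line and never depend on $N$. Until Section 7 they are absolute, and $h=0$.

### The exploration

Fix a nonempty source $A\subset V_N^\circ$. For vertices $x$ and integers $t\ge0$, put
$$F(x)=D_0(A,x),\quad \Sigma_t=\{F=t\},\quad \mathcal C_t=\{F\le t\},\quad d_t(z)=\operatorname{dist}(z,\mathcal C_t).$$
Write $\mathcal C_\infty=\{F<\infty\}$.

Let $I_0=A$. Obtain $I_{t+1}$ from $I_t$ by following every edge from every vertex of $\Sigma_t$, up to the first zero of $\phi$ or the other endpoint. Let $\mathcal F_t$ be generated by $I_t$ and the field on it. Every vertex of $\mathcal C_t$ is joined to $A$ within $\mathcal C_t$, and $\phi\ge0$ on $I_t\setminus A$.

A variable $Y\ge0$ is $O_G(s)$ if $\mathbb P(Y>\lambda s)\le Ce^{-c\lambda^2}$ for all $\lambda>0$. Let $H_S$ denote harmonic extension from the boundary of a box $S$. We use the standard Green function, heat kernel and gradient estimates in boxes [9], and the following facts.

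**(M) Markov property** ([11]; [7, Section 2]). Condition on $\mathcal F_t$, and possibly also on the field on a deterministic subgraph. The remaining field is the harmonic extension of the revealed values plus a zero-boundary GFF.

**(B) Beurling estimate** [9, Section 6.8]. Suppose a lattice path joins $B(w,d)$ to $\partial B(w,s)$. A simple random walk from $w$ reaches $\partial B(w,s)$ before hitting the path with probability at most $C(d/s)^{1/2}$.

**(G) Harmonic parts.** Let $\psi$ be a zero-boundary GFF on $B(z,R)\supset S=B(w,s)$. Then $\operatorname{Var}H_S\psi(w)\le C\log(2R/s)$. If $w\in B(z,R/2)$, this variance equals $\frac1{2\pi}\log(R/s)+O(1)$. The oscillation of $H_S\psi$ on $B(w,s/2)$ is $O_G(1)$. The last assertion follows from [3, Lemmas 3.5 and 3.10] and Gaussian concentration; compare [5, Section 3.2].

### Currents

Let $X$ be Brownian motion on the metric graph, with law $\mathbf P_w$. The successive vertices it visits form a simple random walk. From a vertex outside $I_t$, it first meets $I_t$ at a zero of $\phi$, a vertex of $\Sigma_t$, or a negative vertex of $A$.

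For a box $U\subset V_N$, let $\tau$ be the hitting time of $I_t\cup\partial U$, and put $v_t^U(y)=\mathbf P_y(X_\tau\notin I_t)$. Let $G_t^U$ be the Green function killed at $\tau$, and $G^U$ the one killed only on $\partial U$. Both are normalized as GFF covariances.

Let $w\in U^\circ\setminus I_t$, and let $x$ lie in $\Sigma_t\cap U^\circ$ or in $\partial U\setminus I_t$. A last-step decomposition gives
$$\mathbf P_w(X_\tau=x)=\sum_{y\sim x}G_t^U(w,y).\tag{2.1}$$
For $y$ in a box $U'$, the strong Markov property gives
$$v_t^U(y)\le v_t^{U'}(y)\max_{U'}v_t^U\quad(U'\subset U),\qquad G_t^U(w,y)\le v_t^{U'}(y)\max_{U'}G^U(w,\cdot)\quad(w\notin U').\tag{2.2}$$

The *current* from $x\in U^\circ$ to $\partial U$, at the moment $x$ is discovered, is
$$J^U(x)=\phi_x\sum_{y\sim x}v^U_{F(x)}(y).$$
Set $J^U(x)=0$ if $F(x)=\infty$.

### Squares

A *square* is a set $Q=z_Q+\{0,\dots,r-1\}^2$, where the side $r=r_Q\ge1$ is a power of two and $z_Q\in r\mathbb Z^2$. For $\lambda\ge2$ write $\lambda Q=B(z_Q,\lambda r)$. Define
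$$Z_t(Q)=\sum_{x\in\Sigma_t\cap Q}J^{4Q}(x),\qquad Z(Q)=\sum_tZ_t(Q)\le4\sum_{x\in Q}|\phi_x|.\tag{2.3}$$

Let $\Lambda$ be a large power of two, fixed in Lemma 7, and put $\hat Q=\Lambda Q$. Call $Q$ *admissible* if $\hat Q\subset V_N\setminus A$. For such $Q$, let $\mathcal G_Q$ be generated by the field on edges with no endpoint in $\hat Q^\circ$. Write $\|\cdot\|_{a|Q}$ for the conditional $L^a$ norm given $\mathcal G_Q$. Put
$$b_Q=H_{\hat Q}\phi,\qquad m_Q=b_Q(z_Q),\qquad o_Q=\max_{(\Lambda/2)Q}|b_Q-m_Q|,\qquad M_Q=1+|m_Q|+o_Q.$$

Write $Q'\prec Q$ if $\hat Q'\subset(\Lambda/2)Q$, and call $k=\log_2(r_Q/r_{Q'})$ the *depth* of $Q'$. Given $\mathcal G_Q$, fact (G) shows that $m_{Q'}$ is Gaussian with mean $b_Q(z_{Q'})$ and variance at most $Ck$. It also gives
$$o_{Q'}\le\operatorname*{osc}_{(\Lambda/2)Q'}b_Q+O_G(1),\qquad \|M_{Q'}\|_{a|Q}\le C_a(M_Q+\sqrt k).\tag{2.4}$$
Unconditionally, $\|M_Q\|_a\le C_a\sqrt{\log(2N/r_Q)}$.

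Fix $p=17/8$. Let $L=L(N,A)\ge1$ be the least number such that, almost surely,
$$\|Z(Q)\|_{p|Q}\le L\,M_Q^2\,r_Q\qquad\text{for every admissible }Q.\tag{2.5}$$
It is finite by (2.3). Our main estimate is the following.

**Theorem 3.** $L$ is bounded by an absolute constant.

## 3. A deterministic inequality for currents

**Lemma 4.** Let $U=B(z,R)\subset V_N$ and $\vartheta<1$. Let $\mathcal Q$ be a family of squares of common side $r$, each satisfying $32Q\subset B(z,\vartheta R)\setminus A$. Then
$$\sum_{Q\in\mathcal Q}\sum_{x\in Q}J^U(x)\le C_\vartheta\Big(\sum_{Q\in\mathcal Q}Z(Q)^2\Big)^{1/2}.$$

*Proof.* List the squares that meet $\mathcal C_\infty$ as $Q_1,\dots,Q_n$, so that $t_i=\min_{Q_i}F$ is nondecreasing. Put $\omega_i=\max_{4Q_i}v^U_{t_i}$. Since $v_t^U$ decreases in $t$, (2.2) bounds the left side by $\sum_i\omega_iZ(Q_i)$. It suffices to prove $\sum_i\omega_i^2\le C_\vartheta$.

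Let $S$ be the continuous-time walk with generator $\Delta f(x)=\sum_{y\sim x}(f_y-f_x)$. For small $\varepsilon\le1$, put $\mu_i=\varepsilon r^{-2}\mathbf 1_{Q_1\cup\dots\cup Q_i}$. Let $u_i$ be the probability that $S$, killed at rate $\mu_i$, reaches $\partial U$. Then $\Delta u_i=\mu_iu_i$ in $U^\circ$, and $u_i\le u_{i-1}$. For every $l$,
$$\max_{8Q_l}u_i\le C\operatorname*{avg}_{16Q_l}u_i\le C'\min_{8Q_l}u_i.\tag{3.1}$$
The first inequality is the mean value inequality for subharmonic functions. The second follows from the heat kernel lower bound, by running $S$ for time $r^2$ inside $32Q_l$.

*Step 1: $v_{t_i}^U\le u_i$ if $\varepsilon$ is small.* Write $t=t_i$, and let $T$ be the hitting time of $\mathcal C_t\cup\partial U$ by $S$. Dynkin's formula gives
$$u_i(x)\ge v_t^U(x)+\mathbf E_x[u_i(S_T);S_T\in\mathcal C_t]-\mathbf E_x\int_0^T(\mu_iu_i)(S_s)\,ds.\tag{3.2}$$
For $l\le i$, the set $\mathcal C_t$ joins $Q_l$ to the complement of $8Q_l$. From any point of $Q_l$, with probability at least $c$, the walk makes a circuit around $Q_l$ within time $r^2$ without leaving $8Q_l$. Such a circuit meets $\mathcal C_t$. Hence
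$$c\,\mathbf E_x\int_0^T\mathbf 1_{S_s\in Q_l}\,ds\le\int_0^\infty\mathbf P_x(s<T\le s+r^2,\ S_T\in\mathcal C_t\cap8Q_l)\,ds\le r^2\,\mathbf P_x(S_T\in\mathcal C_t\cap8Q_l).$$
The boxes $8Q_l$ have bounded overlap. By (3.1), the integral term in (3.2) is therefore at most $C\varepsilon\,\mathbf E_x[u_i(S_T);S_T\in\mathcal C_t]$. Fix $\varepsilon$ with $C\varepsilon\le1$.

*Step 2: telescoping.* Put $\kappa_i=\sum_x\mu_i(x)u_i(x)$. We have $1-u_i=G^U(\mu_iu_i)$, so the symmetry of $G^U$ gives
$$\sum\mu_{i-1}u_{i-1}(1-u_i)=\sum\mu_iu_i(1-u_{i-1}).$$
Rearranging, and using (3.1) and Step 1,
$$\kappa_i-\kappa_{i-1}=\sum(\mu_i-\mu_{i-1})u_iu_{i-1}\ge\varepsilon\min_{Q_i}u_i^2\ge c\,\omega_i^2.$$
Finally, $1\ge G^U(\mu_nu_n)(z)\ge c_\vartheta\kappa_n$. Summing over $i$ completes the proof. ∎

## 4. Currents and coarse heights

Suppose $g(w)=\mathbf E_w[\psi(X_\tau)]$, where $\psi\le0$ on the part of $I_t$ inside a box $B\subset U$. Then $g^+$ vanishes on $\mathcal C_t\cap B$. It is also discrete subharmonic on $B^\circ$, as one sees by stopping $X$ at a neighbouring vertex or on $I_t$. We apply the next lemma only to functions of this form. Its proof is a classical argument of Domar type.

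**Lemma 5.** Suppose $B(z,s)\cap A=\emptyset$, where $s\ge1$ is an integer. Let $u\ge0$ be subharmonic in this box and vanish on $\mathcal C_t$. If $u(w)\le a(1+s/d_t(w))$ throughout the box, then
$$u(z)\le Ca\min\{1,d_t(z)/s\}^{1/2}.$$

*Proof.* Put $\ell(w)=s-|w-z|$, and let $w$ maximize $\ell u$. We may assume that the maximum is positive. On $B(w,\ell(w)/2)$ we have $u\le2u(w)$. If $d_t(w)\le\delta\ell(w)$, then (B) gives $u(w)\le C\sqrt\delta\,u(w)$. This is false for a small absolute $\delta$.

So $d_t(w)>\delta\ell(w)$, and $\ell(w)u(w)\le as(1+1/\delta)$. Thus $u\le Ca$ on $B(z,s/2)$. Apply (B) once more, at $z$. ∎

For admissible $Q$ of side $r$, let $\bar\phi_t=\mathbb E[\phi\mid\mathcal F_t\vee\mathcal G_Q]$. In $\hat Q$, this function is harmonic off $I_t$ and equals $\phi\ge0$ on $I_t$. Define
$$\Xi_Q=\sup_t\max_{w\in(\Lambda/2)Q}\frac{d_t(w)\wedge r}{r}\,|\bar\phi_t(w)-b_Q(w)|,\qquad \zeta_Q=1+o_Q+\Xi_Q.$$
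Thus
$$|\bar\phi_t(w)-m_Q|\le\zeta_Q\,(1+r/d_t(w))\qquad\text{on }(\Lambda/2)Q.\tag{4.1}$$

**Lemma 6.** Conditionally on $\mathcal G_Q$, the variable $\Xi_Q$ is $O_G(1)$.

*Proof.* Put $\psi=\phi-b_Q$ and $d=d_t(w)\wedge r$. If $d\ge8$, choose a power of two $s\in(d/16,d/8]$ and a point $w'\in s\mathbb Z^2$ with $|w-w'|\le s$. The box $S=B(w',2s)$ misses $I_t$, so
$$\bar\phi_t(w)-b_Q(w)=\mathbb E[H_S\psi(w)\mid\mathcal F_t\vee\mathcal G_Q].$$
If $d<8$, use $\psi(w)$ in place of $H_S\psi(w)$. It follows that $\Xi_Q\le16\sup_t\mathbb E[\Xi'\mid\mathcal F_t\vee\mathcal G_Q]$, where
$$\Xi'=\frac1r\max_{\hat Q}|\psi|+\max_{s,w'}\frac sr\max_{B(w',s)}|H_{B(w',2s)}\psi|.$$
At scale $s$ there are at most $C(r/s)^2$ terms. By (G), each is $O_G\big((s/r)\sqrt{\log(2r/s)}\big)$. A union bound shows that $\Xi'$ is $O_G(1)$, and Doob's inequality finishes the proof. ∎

Call $Q$ *high* if $m_Q\ge8\zeta_Q$. Let $Z^*(Q)$ be the sum of $Z(Q')$ over the boundedly many squares $Q'$ of side $r_Q$ that meet $(\Lambda/2)Q$.

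**Lemma 7.** If $\Lambda$ is large enough, then every admissible $Q$ of side $r$ has the following properties.

(a) $Z_t(Q)\le C(|m_Q|+\zeta_Q)$ for all $t$.

(b) If $m_Q\le-8\zeta_Q$, then $Z(Q)=0$.

(c) If $Q$ is high, the number of times $t$ with $7r\le d_t(z_Q)\le17r$ is at most $C\min\{r^2,Z^*(Q)\}$.

*Proof.* (a) Put $M=|m_Q|+\zeta_Q$ and $U=4Q$. By (4.1) and Lemma 5 with $s=r$, we have $\bar\phi_t^-\le CM$ on $U$. Consequently
$$a(w):=\mathbf E_w[\phi(X_\tau);X_\tau\in\Sigma_t\cap Q]\le\bar\phi_t(w)+CM.$$
For $w\in\partial(2Q)$, the box $B(w,r)$ misses $Q$. Lemma 5 applied there gives $a(w)\le CM$.

The function $a$ is subharmonic in $U^\circ\setminus2Q$ and vanishes on $\partial U$. By gambler's ruin, $a\le CM/r$ at the $O(r)$ vertices of $U^\circ$ adjacent to $\partial U$. Using (2.1) twice and the symmetry of $G_t^U$,
$$Z_t(Q)\le\sum_{w'\in\partial U}\ \sum_{w\sim w',\,w\in U^\circ}a(w)\le CM.$$

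For (b) and (c), write $m=m_Q$ and suppose $7r\le d_t(z_Q)\le17r$. By (4.1), $|\bar\phi_t(z_Q)-m|\le|m|/4$. Now let $u$ be subharmonic in $(\Lambda/4)Q$, vanish on $\mathcal C_t$, and satisfy $0\le u\le|\bar\phi_t|$. Lemma 5 with $s=\Lambda r/4$ gives
$$u(z_Q)\le C\Lambda^{-1/2}|m|\le|m|/4.\tag{4.2}$$
This $C$ does not depend on $\Lambda$, and we fix $\Lambda$ so that the last inequality holds.

(b) If $\mathcal C_\infty$ meets $Q$, then $d_t(z_Q)=7r$ at some time. At that time $\bar\phi_t^-(z_Q)\ge3|m|/4$, contradicting (4.2).

(c) Take $U=(\Lambda/2)Q$ and $a(w)=\mathbf E_w[\phi(X_\tau);X_\tau\notin\partial U]\ge0$. Applying (4.2) to $(\bar\phi_t-a)^+$ gives
$$1\le m/2\le a(z_Q)=\sum_{x\in\Sigma_t\cap U^\circ}\phi_x\sum_{y\sim x}G_t^U(z_Q,y).$$
In particular $\Sigma_t$ meets $U$, which happens for at most $Cr^2$ values of $t$.

If a square $Q'$ of side $r$ meets $\Sigma_t$, then $4Q'$ is at distance at least $2r$ from $z_Q$. Hence $G^U(z_Q,\cdot)\le C$ on $4Q'$. By (2.2), we get $1\le C\sum_{Q'\cap U\ne\emptyset}Z_t(Q')$. Sum this over the times in question. ∎

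## 5. Proof of Theorem 3

The next proposition improves (2.5) when the coarse height is far from zero.

**Proposition 8.** For every admissible $Q$ of side $r$,
$$\big\|(Z(Q)-CM_Qr)^+\big\|_{2|Q}\le CLr\,\frac{(1+o_Q)^3}{1+|m_Q|}.$$

### 5.1 Theorem 3 from Proposition 8

Fix an admissible $Q$ of side $r$, and condition on $\mathcal G_Q$. Let $k\ge M_Q^2+k_0$ be an integer, where $k_0$ is a large constant. We claim that
$$Z(Q)/r\le X_k+Y_k,\qquad \|X_k\|_6\le C\sqrt k,\qquad \|Y_k\|_2^2\le CL^2k^{-1/4}.\tag{5.1}$$

Suppose first that $2^k\le r$. Apply Lemma 4, with $U=4Q$, to the $4^k$ subsquares $Q'\subset Q$ of depth $k$. It gives the decomposition with
$$X_k=C\big(\operatorname{avg}M_{Q'}^2\big)^{1/2},\qquad Y_k=C\Big(\operatorname{avg}\big[(Z(Q')/r_{Q'}-CM_{Q'})^+\big]^2\Big)^{1/2}.$$
The bound on $X_k$ follows from (2.4).

By (2.4) and the gradient estimate, $o_{Q'}\le C2^{-k}o_Q+O_G(1)$, so $o_{Q'}$ has bounded moments. The Gaussian variable $m_{Q'}$ has variance at least $ck$, so $\mathbb E(1+|m_{Q'}|)^{-4}\le Ck^{-1/2}$. Proposition 8 and Cauchy–Schwarz now give the bound on $Y_k$.

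If $32\le r<2^k$, apply Lemma 4 to unit squares and use (2.3), taking $Y_k=0$. If $r<32$, use (2.3) directly. This proves (5.1).

For $\lambda\ge M_Q^2+k_0$, take $k=\lceil\lambda\rceil$. Markov's inequality yields
$$\mathbb P(Z(Q)/r>2\lambda)\le C\lambda^{-3}+CL^2\lambda^{-9/4}.$$
Since $p<9/4$, integration gives $\mathbb E(Z(Q)/r)^p\le CM_Q^{2p}+CL^2$. By the minimality of $L$, we obtain $L^p\le CL^2$. As $p>2$ and $L<\infty$, this proves $L\le C$. ∎

### 5.2 Proof of Proposition 8

In the rest of this section and in Section 6, all probabilities are conditional on $\mathcal G_Q$. Put $H=|m_Q|$, and let $H_0$ be a large constant, chosen last.

**Reductions.** If $H<H_0(1+o_Q)$, the claim follows from (2.5). So assume $H\ge H_0(1+o_Q)$. We must show that $Z(Q)$ is at most $CHr$ plus a variable of $L^2$ norm at most $CLr/H$.

By (2.5) and Hölder's inequality, we may discard any event of probability at most $Ce^{-H}$. By Lemma 6, we may thus assume $8\zeta_Q\le H$. If $m_Q<0$, Lemma 7(b) finishes the proof. If $r\le H_0$, Lemma 7(a) gives $Z(Q)\le CHr^2\le C'Hr$. We are left with $m_Q=H$ and $r>H_0$.

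Let $\rho$ be the least power of two with $\rho\ge\max\{1,rH^{-8}\}$. Then $H_0/2\le r/\rho\le H^8$. Every smaller square used below has side at most $\rho$ and lies within distance $C\rho$ of $5Q$. All these squares are therefore $\prec Q$.

Let $E$ be the event that the following hold, where $k$ denotes the depth of $Q'$:

- $8\zeta_Q\le H$;
- $8\zeta_{Q'}\le H/2+k^{3/5}$ for all $Q'\prec Q$;
- $H/2+k^{3/5}\le m_{Q'}\le2H$ for all $Q'\prec Q$ of side $\rho$.

By Lemma 6, (2.4) and a union bound,
$$\mathbb P(E^c)\le C\sum_{k\ge0}4^ke^{-c(H+k^{3/5})^2}+CH^{16}e^{-cH^2/\log H}\le Ce^{-H}.$$
So it suffices to bound $Z(Q)$ on $E$. On that event,
$$m_{Q'}\ge H/2+k^{3/5}\quad\Longrightarrow\quad Q'\text{ is high}.\tag{5.2}$$

**Arrival times.** Below, $s$ and $s'$ are powers of two in $[1,\rho]$. For $z\in\mathbb R^2$ with $|z-z_Q|\le5r$, let $Q_s(z)$ be the square of side $s$ containing $\lfloor z\rfloor$. Put
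$$T(z,a)=\inf\{t:d_t(z)\le a\},\qquad R(z,s)=\sum_{s'\le s}\min\{s'^2,Z^*(Q_{s'}(z))\}\le2s^2.$$
On $E$, let $s(z)$ be the least $s$ such that $Q_{s'}(z)$ is high for all $s'\in[s,\rho]$. Define $\hat T(z)=T(z,8s(z))$.

If $Q_s(z)$ is high, Lemma 7(c) gives
$$T(z,8s)\le T(z,16s)+C\min\{s^2,Z^*(Q_s(z))\}.$$
Summing over scales,
$$\hat T(z)\le T(z,16s)+CR(z,s)\qquad\text{if }s(z)\le s.\tag{5.3}$$
Suppose now that $s(z),s(z')\le s$ and $|z-z'|\le8s$. Then $T(z',16s)\le T(z,8s)\le\hat T(z)$, so
$$\hat T(z')\le\hat T(z)+CR(z',s).\tag{5.4}$$

Let $\mathcal N=\rho\mathbb Z^2\cap4Q$. The following lemma is proved in Section 6.

**Lemma 9.** Let $z,z'$ be adjacent points of $\mathcal N$. On an extension of the probability space there is a variable $R_{zz'}\ge0$, with $\|R_{zz'}\|_2\le CL\rho e^{-c\sqrt H}$, such that on $E$
$$\hat T(z')\le\hat T(z)+C\rho+R_{zz'}.$$

**Conclusion.** We may assume $t_0:=\min_QF<\infty$, since otherwise $Z(Q)=0$. The set $\mathcal C_{t_0}$ meets $\partial(2Q)$. Hence $T(z,16\rho)\le t_0$ for some $z\in\mathcal N\cap\partial(2Q)$.

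Put $t_1=\max_{\mathcal N}\hat T$. By (5.3) and Lemma 9,
$$t_1-t_0\le Cr+\sum_{z,z'}R_{zz'}+C\max_{z\in\mathcal N\cap\partial(2Q)}R(z,\rho).$$
The sum has at most $CH^{16}$ terms, so its $L^2$ norm is at most $CLrH^{-2}$.

If $\rho=1$, the maximum is at most $2$. If $\rho>1$, then $r/\rho\ge H^8/2$. By (2.4) and (2.5), $\|R(z,\rho)\|_2\le CLH^2\rho$. The maximum is over $O(r/\rho)$ points, so its $L^2$ norm is at most
$$C(r/\rho)^{1/2}LH^2\rho\le CLrH^{-2}.$$
By Lemma 7(a), $\sum_{t<t_1}Z_t(Q)\le CH(t_1-t_0)^+$. This is a bound of the required form.

For $t\ge t_1$, every point of $4Q$ is within $9\rho$ of $\mathcal C_t$. Iterating (B) gives $v_t^{4Q}\le Ce^{-cr/\rho}$ on $2Q$. By (2.2),
$$\sum_{t\ge t_1}Z_t(Q)\le Ce^{-cr/\rho}\sum_{Q'\subset Q,\ r_{Q'}=\rho}Z(Q').$$
If $\rho=1$, Lemma 7(a) bounds the right side on $E$ by $Ce^{-cr}r^2H\le CH$. If $\rho>1$, its $L^2$ norm is at most $Ce^{-cH^8}H^{18}L\rho\le CLr/H$. This proves Proposition 8, given Lemma 9. ∎

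## 6. Bent curves: proof of Lemma 9

### 6.1 Geometry

Let $K$ be a large power of two, fixed in Section 6.2. Put
$$s_j=\rho K^{-j},\qquad \theta_j=\tfrac1{10}(j+1)^{-2/3},$$
and let $n$ be the last index with $s_n\ge1$.

Generation $0$ is the segment $[z,z']$. A segment $S$ of generation $j<n$, with Euclidean length $\ell_j$, receives a sign $\sigma=\pm1$. Use orthonormal coordinates in which $S=[0,\ell_j]\times\{0\}$. Replace $S$ by the two-segment path through $(\ell_j/2,\sigma\theta_j\ell_j)$, and cut this path into $K$ equal *children*. The $K/2$ children nearest the apex are *central*.

Since $\prod_j(1+4\theta_j^2)^{1/2}\le2$, we have $s_j\le\ell_j\le2s_j$. All descendants of $S$ lie within distance $4\theta_js_j$ of $S$.

A *lineage* $\pi$ of length $j$ specifies a sign $\sigma_i$ and a child for each $i<j$. It determines segments $S_0,\dots,S_j$. Put $\chi_i=1$ if $S_{i+1}$ is central, and $\chi_i=0$ otherwise.

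### 6.2 Test functions

Fix a compactly supported, continuous, piecewise affine function $f(u,v)$. We require it to be odd in $v$, nonnegative for $v\ge0$, and equal to $1$ on $[0,1]\times[\frac12,1]$.

Let $j_*$ be the first $j$ with $\theta_js_j<100$. For $j<j_*$, define in the coordinates of $S_j$
$$f_j(u,v)=\sqrt{\theta_j}\,f\big(u/\ell_j,\ v/(\theta_j\ell_j)\big).$$
Its support meets $O(\theta_js_j^2)$ edges. With constants independent of $K$,
$$\|f_j\|_\infty\le C\sqrt{\theta_j},\quad \operatorname{Lip}f_j\le\frac C{\sqrt{\theta_j}\,s_j},\quad \sum_{\text{edges}}|\nabla f_j|\le C\sqrt{\theta_j}\,s_j,\quad c\le\mathcal E(f_j,f_j)\le C.$$
For the lower bound on the energy, note that along each of $cs_j$ parallel lattice lines, $f_j$ changes by $2\sqrt{\theta_j}$ within $C\theta_js_j$ steps.

Apply Gram–Schmidt in $\mathcal E$ along the lineage:
$$e_j=\sum_{i<j}\mathcal E(f_j,g_i)g_i,\qquad g_j=\frac{f_j-e_j}{\mathcal E(f_j-e_j,f_j-e_j)^{1/2}}.$$
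We claim that, for a suitable $C_1$ and all large $K$,
$$\|g_j\|_\infty\le C_1\sqrt{\theta_j},\qquad \operatorname{Lip}g_j\le\frac{C_1}{\sqrt{\theta_j}\,s_j}.\tag{6.1}$$
Indeed, if (6.1) holds for $i<j$, then $|\mathcal E(f_j,g_i)|\le CC_1K^{i-j}\sqrt{\theta_j/\theta_i}$. Hence
$$\|e_j\|_\infty\le\frac{CC_1^2}K\sqrt{\theta_j},\qquad \operatorname{Lip}e_j\le\frac{CC_1^2}{K\sqrt{\theta_j}\,s_j},\qquad \mathcal E(e_j,e_j)^{1/2}\le\frac{CC_1}K.$$
Choosing first $C_1$ and then $K$ large closes the induction. It also keeps the normalizing denominators in $[c,C]$.

Let $w$ be an endpoint of $S_j$, and let $i<j\wedge j_*$. On $S_{i+1}$ we have $\sigma_if_i\ge\chi_i\sqrt{\theta_i}$, and $w$ is within $4\theta_is_i/K$ of $S_{i+1}$. Thus $\sigma_i(f_i-e_i)(w)\ge(\chi_i-C/K)\sqrt{\theta_i}$. We now fix $K$ so large that, for some $c_1>0$,
$$\sigma_ig_i(w)\ge c_1\sqrt{\theta_i}\,(\chi_i-\tfrac14).\tag{6.2}$$

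For $j\ge j_*$, set $g_j=0$. If $j_*\le n$, then $K^{n-j_*}\le s_{j_*}<100/\theta_{j_*}$, which implies $\sum_{j_*\le i<n}\sqrt{\theta_i}\le C$. Therefore
$$\sum_{i<j\wedge j_*}\sqrt{\theta_i}\ge cj^{2/3}-C\qquad(j\le n).\tag{6.3}$$

### 6.3 Choosing the signs

Put $Y_i=\mathcal E(\phi-b_Q,g_i)$. Along a fixed lineage, the $Y_i$ with $i<j_*$ are independent standard normal variables. They are the coordinates of the orthogonal projection of $\phi-b_Q$ onto the span of the $g_i$, and the orthogonal remainder is independent of them.

Let $q(y)=\frac12+\frac14\tanh y$. Given $\phi$ and the earlier generations, each segment of generation $i$ independently takes the sign $\sigma$ with probability $q(\sigma Y_i)$. Here $Y_i$ is computed from that segment's own lineage.

Given $\phi$, a lineage $\pi$ of length $j$ then occurs with probability $2^{-j}W_\pi$, where
$$W_\pi=\prod_{i<j}2q(\sigma_iY_i),\qquad \mathbb EW_\pi=1.$$
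Let $\mathbb P_\pi=W_\pi\cdot\mathbb P$. Under $\overline{\mathbb P}_j$, choose $\pi$ uniformly among the $(2K)^j$ lineages and then sample $\phi$ from $\mathbb P_\pi$. For every function $\Phi\ge0$,
$$\mathbb E\Big[K^{-j}\sum_{\pi\text{ occurring, of length }j}\Phi(\pi,\phi)\Big]=\overline{\mathbb E}_j\Phi.\tag{6.4}$$

Under $\mathbb P_\pi$, the variables $\sigma_iY_i$, $i<j\wedge j_*$, are independent with density $2q$ relative to the standard normal law. The function $2q$ is increasing, nonconstant, and takes values in $[\frac12,\frac32]$. Comparing distribution functions shows that the increasing transport map from the normal law to this law moves every point to the right by at most $2$.

So under $\mathbb P_\pi$ the vertex field can be written as
$$\phi=\phi'+\Psi,\qquad \Psi=\sum_{i<j\wedge j_*}\eta_i\sigma_ig_i.\tag{6.5}$$
Here $\phi'$ has law $\mathbb P$. The $\eta_i\in[0,2]$ are i.i.d., with positive mean and a law that does not depend on $\pi$. We do not need them to be independent of $\phi'$.

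By (6.1), $\|\Psi\|_\infty\le Cj$. Moreover, if $|w-w'|\le Cs_j$, then
$$|\Psi(w)-\Psi(w')|\le C\sum_{i<j}\min\big\{\sqrt{\theta_i},\,K^{i-j}/\sqrt{\theta_i}\big\}\le C\sum_{i<j}K^{(i-j)/2}\le C.\tag{6.6}$$

### 6.4 Bad segments

Let $S$ be a segment of generation $j<n$. Consider the boundedly many squares $Q'=Q_s(w)$ with $s_{j+1}\le s\le s_j$ and $\operatorname{dist}(w,S)\le s_j$. Call $S$ *good* if each of them satisfies $m_{Q'}\ge H/2+k^{3/5}$, where $k$ is its depth. Otherwise call $S$ *bad*. Let $R_S$ be the sum of $R(w,s_j)$ over the two endpoints $w$ of $S$.

**Claim A.** $\overline{\mathbb P}_j(S_j\text{ is bad})\le C\exp(-c\sqrt H-cj^{1/3})$.

*Proof.* Each relevant $Q'$ has depth $k\le C(j+\log H)$. The height $m_{Q'}$ is an average of the field over points within $Cs_j$ of $S_j$. By (6.2), (6.5) and (6.6),
$$m_{Q'}(\phi)\ge m_{Q'}(\phi')+c_1\sum_{i<j\wedge j_*}\sqrt{\theta_i}\,\eta_i(\chi_i-\tfrac14)-C.$$
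Given $\pi$, the first term is Gaussian with mean at least $0.9H$ and variance at most $C(j+\log H)$. The $\chi_i$ are independent fair bits, independent of the $\eta_i$. So the sum has bounded independent terms, and by (6.3) its mean is at least $cj^{2/3}-C$.

Since $3/5<2/3$ and $H\ge H_0$ is large, badness forces one of these two terms to fall at least $cx$ below its mean, where $x=H+j^{2/3}$. By Gaussian tails and Hoeffding's inequality, this has probability at most
$$C\exp\big(-cx^2/(j+\log H)\big)\le Ce^{-c\sqrt x}.\qquad∎$$

**Claim B.** Let $p'=33/16\in(2,p)$. For every lineage $\pi$ of length $j$,
$$\|R_{S_j}\|_{L^{p'}(\mathbb P_\pi)}\le C(H+j)^CLs_j.$$

*Proof.* Let $Q'$ be a square of side $s=2^{-l}s_j$ that appears in $R_{S_j}$. Let $\psi$ equal $\phi-b_{Q'}$ in $\hat Q'$ and zero elsewhere. It is independent of $\mathcal G_{Q'}$. Put $\delta_i=\mathcal E(\psi,g_i)$. Then $Y_i-\delta_i$ is $\mathcal G_{Q'}$-measurable, and by (6.1)
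$$\operatorname{Var}\delta_i\le\sum_{\text{edges of }\hat Q'}|\nabla g_i|^2\le C(j+1)K^{2(i-j)}.$$

Let $W'$ be the product $W_\pi$ with each $Y_i$ replaced by $Y_i-\delta_i$. Since $|\log q(y)-\log q(y')|\le2(|y-y'|\wedge1)$,
$$\Gamma^{-1}W'\le W_\pi\le\Gamma W',\qquad \Gamma=\exp\Big(2\sum_{i<j}(|\delta_i|\wedge1)\Big).$$
Bound the last $\lceil\log_K(j+1)\rceil$ summands by $1$. The standard deviations of the remaining $\delta_i$ have bounded sum. Hence $\|\Gamma\|_a\le C_a(j+1)^C$ for every finite $a$. Also, $\Gamma$ is independent of $\mathcal G_{Q'}$.

Hölder's inequality and (2.5) now give
$$\mathbb E[W_\pi Z(Q')^{p'}\mid\mathcal G_{Q'}]\le C(j+1)^C\,W'\,(LM_{Q'}^2s)^{p'}.$$
By Jensen's inequality, $W'\le\mathbb E\Gamma\cdot\mathbb E[W_\pi\mid\mathcal G_{Q'}]$. Therefore
$$\mathbb E_\pi Z(Q')^{p'}\le C(j+1)^C(Ls)^{p'}\,\mathbb E_\pi M_{Q'}^{2p'}.$$
By (6.5) and (2.4), the $L^{2p'}(\mathbb P_\pi)$ norm of $M_{Q'}$ is at most $C(H+j+l)$. There are boundedly many squares for each $l$. Summing their norms over $l\ge0$ proves the claim. ∎

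### 6.5 Conclusion

Starting from $[z,z']$, refine good segments, and stop at bad segments or at generation $n$. The stopped segments form a chain from $z$ to $z'$.

All proper ancestors of a stopped segment are good. So on $E$, by (5.2), the endpoints $w$ of a stopped segment of generation $j$ satisfy $s(w)\le s_j$. Apply (5.4) along the chain. There are at most $K^n\le\rho$ segments of generation $n$, and each costs at most $C$ because $s_n<K$. We obtain
$$\hat T(z')\le\hat T(z)+C\rho+R_{zz'},\qquad R_{zz'}:=C\sum_{j<n}\ \sum_{S\text{ bad, of generation }j}R_S.$$

By Cauchy–Schwarz, (6.4) and Hölder's inequality, the $j$-th inner sum has $L^2$ norm at most
$$K^j\,\overline{\mathbb P}_j(S_j\text{ is bad})^{1/2-1/p'}\,\|R_{S_j}\|_{L^{p'}(\overline{\mathbb P}_j)}\le CL\rho\,(H+j)^Ce^{-c\sqrt H-cj^{1/3}}.$$
Summing over $j$ proves Lemma 9. This completes the proofs of Proposition 8 and Theorem 3. ∎

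## 7. From currents to distances

Put $\Pi_t=\sum_{x\in\Sigma_t}J^{V_N}(x)$. Write $G=G^{V_N}$, $G_t=G_t^{V_N}$ and $v_t=v_t^{V_N}$. The next lemma says that a front carrying little current is unlikely to travel far. Its proof uses an exponential form of the exploration martingale of [7].

**Lemma 10.** Let the field have constant boundary value $b\ge0$. Let $\beta<\gamma<1$, let $A\subset V_{\beta N}$, and let $N$ be large. On the event $\{\mathcal C_t\subset V_{\beta N}\}$,
$$\mathbb P(\mathcal C_\infty\text{ meets }\partial V_{\gamma N}\mid\mathcal F_t)\le C_{\beta,\gamma}(1+b)\,\Pi_t.$$

*Proof.* Let $T\ge t$ be the first time at which the front is empty or meets $\partial V_{\gamma N}$. Let $\nu$ be the equilibrium measure of $V'=V_{(1+\gamma)N/2}$. It is supported on $\partial V'$, has mass $|\nu|\ge c$, and satisfies $G\nu=1$ on $V'$. For $u\le T$, it follows that $G_u\nu=v_u$ on $V'$. Define
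$$\kappa_u=\sum_w\nu(w)(1-v_u(w)),\qquad n_u=\sum_w\nu(w)\,\mathbf E_w[\phi^-(X_\tau)],$$
where $\tau$ is the hitting time of $I_u\cup\partial V_N$. Negative revealed values occur only on $A$, so $n_u$ is nonincreasing.

By (M) and (2.1), given $\mathcal F_u$, the variable $Y=\sum_w\nu(w)(\phi_w-b)$ is Gaussian with mean $\Pi_u-n_u-b\kappa_u$ and variance $|\nu|-\kappa_u$. With $a=2b+2$,
$$\mathbb E[e^{-aY}\mid\mathcal F_u]=e^{a^2|\nu|/2}\,e^{-a(\Pi_u-n_u+\kappa_u)}.$$
Since $\Pi_T\ge0$ and $n_T\le n_t$, optional stopping gives
$$\mathbb E[1-e^{-a(\kappa_T-\kappa_t)}\mid\mathcal F_t]\le1-e^{-a\Pi_t}\le a\Pi_t.$$

It remains to show that $\kappa_T-\kappa_t\ge c$ if $\mathcal C_T$ meets $\partial V_{\gamma N}$. With probability at least $c$, a walk from $\partial V'$ makes a circuit in the annulus between $V_{\beta N}$ and $\partial V_{\gamma N}$ and then reaches $\partial V_N$, without ever entering $V_{\beta N+2}$. Such a walk hits $I_T$ but not $I_t$. ∎

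### Proof of Theorem 1

Constants may now depend on $h,\alpha,\beta,\gamma$. First take $h=0$ and $A=V_{\alpha N}$. We show that
$$\mathcal Z:=\sum_{x\in V_{\beta N}}J^{V_N}(x)\quad\text{satisfies}\quad\mathbb E\mathcal Z\le CN.\tag{7.1}$$

Interior vertices of $A$ contribute nothing. The $O(N)$ vertices within bounded distance of $\partial A$ each contribute at most $CN^{-1/2}\sqrt{\log N}$ in expectation, by (B).

Every other vertex, at distance $d$ from $A$, lies in an admissible square $Q$ of side $r\asymp d$ with $32Q\subset V_{\gamma N}$. For each $r$, at most $CN/r$ such squares are needed. By Lemma 4 and Theorem 3, their expected total contribution is at most
$$C\Big(\sum_Q\mathbb EZ(Q)^2\Big)^{1/2}\le C\sqrt{Nr}\,\log(2N/r).$$
Summing over dyadic $r\le N$ proves (7.1).

Write $D=D_0(A,\partial V_{\beta N})$. Then $\sum_{t<D}\Pi_t\le\mathcal Z$. If $D>\lambda N$, then either $\mathcal Z>\delta\lambda N$, or $\Pi_t\le\delta$ for some $t<D$. Apply Lemma 10 at the first such $t$. The probability in Theorem 1 is then at most $C/(\delta\lambda)+C\delta$. Taking $\delta=\lambda^{-1/2}$ gives $C\lambda^{-1/2}$.

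For general $h$, choose $g$ equal to $h$ on $V_{\gamma N}$ and to zero on $\partial V_N$, linear on edges, with $\mathcal E(g,g)\le C$. The law of $\phi-g$ has a density relative to the law of $\phi$ that is bounded in $L^3$. The event depends only on the field in $V_{\gamma N}$. Hölder's inequality therefore gives the bound $C(\lambda^{-1/2})^{2/3}=C\lambda^{-1/3}$. ∎

### Proof of Theorem 2

Take $A=\{x\}$ and $D=D_0(x,y)=F(y)$. We first prove
$$\mathbb E[\phi_x\phi_yD;\ D<\infty]\le CN.\tag{7.2}$$

On $\{\phi_x>0,D=\infty\}$, the variable $\phi_y$ is a centred Gaussian given $\mathcal F_\infty$. Hence
$$\mathbb E[\phi_x^+\phi_y;\ t<D<\infty]=\mathbb E[\phi_x^+\phi_y;\ D>t].$$
Condition on $\mathcal F_t$, use (2.1), and sum over $t$. The left side of (7.2) is then at most
$$\mathbb E\Big[\phi_x^+\sum_{w\in\mathcal C_\infty}\phi_w\sum_{w'\sim w}G_{F(w)}(y,w')\Big].\tag{7.3}$$

Consider the maximal squares $Q$ with $2\Lambda Q\subset V_N\setminus\{x,y\}$. They cover all vertices except those within bounded distance of $\{x,y\}\cup\partial V_N$. The uncovered vertices contribute $O(\log^2N)$ to (7.3). Indeed, $G\le C\log N$ everywhere, and $G(y,\cdot)\le C/N$ within bounded distance of $\partial V_N$. By (2.2), a square $Q$ of side $r$ contributes at most
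$$\mathbb E[\phi_x^+Z(Q)]\,\max_{4Q}G(y,\cdot).$$

The box $B=B(x,r)$ is disjoint from $\hat Q$. If $Z(Q)>0$, then the event $\mathcal A=\{D_0(x,\partial B(x,r/4))<\infty\}$ occurs. Both $\mathcal A$ and $\phi_x$ are $\mathcal G_Q$-measurable, so Theorem 3 gives
$$\mathbb E[\phi_x^+Z(Q)]\le Cr\,\mathbb E[\phi_x^+\mathbf 1_{\mathcal A}M_Q^2].$$

Now condition on the field outside $B^\circ$, which determines $M_Q$. Put $b=1+\max_{B(x,r/2)}|H_B\phi|$. On $B(x,r/2)$ we have $\phi\le\psi+b$, where $\psi$ is a zero-boundary GFF in $B$. Apply Lemma 10 to $\psi+b$ in $B$ at time $0$, where $\Pi_0=(\psi_x+b)^+/G^B(x,x)$. The conditional expectation of $\phi_x^+\mathbf 1_{\mathcal A}$ is at most
$$Cb\,\frac{G^B(x,x)+b^2}{G^B(x,x)}\le Cb^3.$$
For bounded $r$, the bound $Cb^3$ is immediate. By (G), we conclude that $\mathbb E[\phi_x^+Z(Q)]\le Cr\log^3(2N/r)$.

For each $r$, there are $O(1)$ squares near $\{x,y\}$, for which $\max_{4Q}G(y,\cdot)\le C\log(2N/r)$. There are $O(N/r)$ squares near $\partial V_N$, for which $\max_{4Q}G(y,\cdot)\le Cr/N$. The total contribution is at most $C\sum_r r\log^4(2N/r)\le CN$, where $r\le N$ is dyadic. This proves (7.2).

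It remains to remove the weight $\phi_x\phi_y$. The symmetry of $\phi_y$ used above shows that, on $\{\phi_x>0\}$,
$$\mathbb P(D<\infty\mid\phi_x)=\mathbb E[\operatorname{sgn}\phi_y\mid\phi_x].$$
The right side is increasing in $\phi_x$. Therefore
$$\mathbb P\big(\phi_x\le\delta\sqrt{G(x,x)}\ \big|\ D<\infty\big)\le\delta,$$
and the same holds for $y$. The identity also recovers Lupu's formula [11],
$$\mathbb P(D<\infty)=\frac1\pi\arcsin\frac{G(x,y)}{\sqrt{G(x,x)G(y,y)}}\ge\frac c{\sqrt{G(x,x)G(y,y)}}.$$
Combining these facts with (7.2) and Markov's inequality,
$$\mathbb P(D>\lambda N\mid D<\infty)\le2\delta+\frac C{\lambda\delta^2}.$$
Take $\delta=\lambda^{-1/3}$. ∎
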